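\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\cc}{\mathbb C}
\newcommand{\rr}{\mathbb R}
\newcommand{\nn}{\mathbb N}
\newcommand{\ee}{\mathbb E}
\newcommand{\pp}{\mathbb P}
\newcommand{\av}{\mathsf E}
\newcommand{\hh}{\mathcal H}
\newcommand{\cone}{\mathcal C}
\renewcommand{\P}{\mathrm P}
\renewcommand{\d}{\mathrm d}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inv}{_{\mathrm{inv}}}
\newcommand{\unif}{_{\mathrm{unif}}}
\newcommand{\pur}{{\bf(Pur)}}
\newcommand{\irr}{{\bf($\phi$-Erg)}}
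\newcommand{\gen}{{\bf(Gen)}}
\newcommand{\loc}{{\bf(Loc)}}

\begin{document}

\title[Universality of the invariant measure]{Universality of the Invariant Measure for Quantum Trajectories of Local Random Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Measuring a chain of qudits site by site after a circuit of depth $t$ produces a quantum trajectory on a space of dimension exponential in $t$. We identify its stationary regime, as seen from a fixed region, when $t$ is large. For brickwork circuits with independent gates drawn from a universal law, and for any initial state, the law of the state left in the region, given the gates, converges to the uniform measure in the Wasserstein metric. The error is at most a negative power of $t$, and it is stretched exponential for Haar gates. It does not grow with the length of the chain. This proves deep thermalization for generic one-dimensional random circuits in the thermodynamic limit. The main tool is a Nash inequality for many copies of the chain, which we derive from the strong subadditivity of entropy.
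\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\mu$ be a measure on $M_D(\cc)$ with $\int v^*v\,\d\mu(v)=\id$. The quantum trajectory defined by $\mu$ is the Markov chain $(\hat x_n)$ on the projective space $\P(\cc^D)$ with kernel
\[
\Pi(\hat x,S)=\int\mathbf 1_S(v\cdot\hat x)\,\|vx\|^2\,\d\mu(v).
\]
It describes the state of a system that is probed again and again, conditioned on the results. Benoist, Fraas, Pautrat and Pellegrini \cite{BFPP} proved that $\Pi$ has a unique invariant probability measure $\nu\inv$ and that, after averaging over a period, every initial law converges to it geometrically in the Wasserstein metric. They need two conditions. The first, \pur, says that no orthogonal projector $\pi$ of rank at least two has $\pi v_1^*\cdots v_n^*v_n\cdots v_1\pi$ proportional to $\pi$ for all $n$ and almost all $v_1,\dots,v_n$. The second, \irr, says that $\supp\mu$ has exactly one minimal nonzero invariant subspace.

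Their theorem does not say what $\nu\inv$ is. This measure has been computed for some specially chosen dynamics \cite{BLV,WTMZ}, and no formula is expected in general. But when the system has many degrees of freedom and $\mu$ comes from chaotic local dynamics, the stationary state is believed to have a universal law when it is observed locally. This is the conjecture of \emph{deep thermalization} \cite{Choi,Cotler,HC}, in the form given to it by Ippoliti and Ho \cite{IH}. We prove it for random circuits in one dimension.

Fix $q\ge2$ and a probability measure $\chi$ on $U(q^2)$. Each of the sites $1,\dots,N$ carries a copy of $\cc^q$, with basis $e_0,\dots,e_{q-1}$. For $x\ge1$ and $s\ge0$ with $x+s$ odd, let $g_{x,s}$ be independent gates of law $\chi$, with $g_{x,s}$ acting on the sites $x$ and $x+1$. The brickwork circuit of depth $t$ sends a unit vector $\Psi_0$ to
\[
\Psi=U_0U_1\cdots U_{t-1}\Psi_0,\qquad U_s=\prod_{x<N}g_{x,s}.
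\]
Thus $s$ counts the layers backwards from the last one. Let $A$ be an interval of sites, and measure all the other sites in the canonical basis. If $\Psi_z$ is the component of $\Psi$ along the outcome $z$, the state left in $A$ has law
\begin{equation}\label{eq:proj}
\nu_A=\sum_z\|\Psi_z\|^2\,\delta_{\hat\Psi_z}.
\end{equation}
This measure, called the projected ensemble, is random through the gates. Ordinary thermalization concerns its barycenter. Deep thermalization asserts that $\nu_A$ itself approaches the uniform measure $\nu\unif$ when $N\to\infty$ and then $t\to\infty$.

To see the quantum trajectory, take $\Psi_0=e_0^{\otimes N}$, $t$ odd and $N$ even, and measure the sites two at a time from right to left. Each new pair of outcomes involves one new diagonal of gates. The sites that have been touched but not yet measured form a memory of dimension $D=q^{t-1}$, and one step applies to it the matrix
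\begin{equation}\label{eq:kraus}
v=(\id\otimes e_z^*)\,g_t\cdots g_1\,(e_0\otimes e_0\otimes\id),\qquad z\in\{0,\dots,q-1\}^2,
\end{equation}
where $g_i$ has law $\chi$ and acts on the factors $i,i+1$ of $(\cc^q)^{\otimes(t+1)}$. Let $\mu_t$ be the sum over $z$ of the laws of these matrices. At the left end of the chain, a \emph{closing step} applies the remaining gates to the memory and measures its sites outside $A$. In this picture the thermodynamic limit $N\to\infty$ is the long-time limit of the trajectory defined by $\mu_t$.

We use two assumptions on the gates.
\begin{description}
\item[\gen] The elements $g^{-1}g'$ with $g,g'\in\supp\chi$ generate a dense subgroup of $PU(q^2)$.
\item[\loc] The law $\chi$ is invariant under left multiplication by $u\otimes u'$ for all $u,u'\in U(q)$.
\end{description}
If $\supp\chi$ contains the identity, \gen\ is the usual universality of a gate set, and the set may be finite. Both assumptions hold for Haar gates. They also hold for any fixed entangling gate that is preceded and followed by independent Haar one-site unitaries, because the product unitaries form a maximal connected subgroup, which no entangling gate normalizes \cite{BB}.

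The Wasserstein metric $W_1$ is taken with respect to the distance $(1-|\langle x,y\rangle|^2)^{1/2}$ on projective space. Throughout the article,
\[
L=\min(t,N).
\]
Our main result is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $\beta>0$ with the following property. Assume \gen\ and let $a\in\nn$. There is a constant $C$, depending only on $q$, $\chi$ and $a$, such that for all $N$ and $t$, every initial state $\Psi_0$ and every interval $A$ of $a$ sites,
\begin{equation}\label{eq:main1}
\ee\,W_1(\nu_A,\nu\unif)\le C\,L^{-\beta}.
\end{equation}
If \loc\ holds as well, then
\begin{equation}\label{eq:main2}
\ee\,W_1(\nu_A,\nu\unif)\le C\exp(-L^{\beta}).
\end{equation}
\end{theorem}

For regions whose size is proportional to the depth, each moment converges exponentially fast.

\begin{theorem}\label{thm:large}
Assume \gen\ and let $r\in\nn$. There are $c,C>0$, depending only on $q$, $\chi$ and $r$, such that for all $N$, $t$, $\Psi_0$ and every interval $A$ with $|A|\le cL$,
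\[
\ee\,\Big\|\int\pi_{\hat x}^{\otimes r}\,\d\nu_A(\hat x)-\int\pi_{\hat x}^{\otimes r}\,\d\nu\unif(\hat x)\Big\|_1\le C\big(q^{-|A|/2}+e^{-cL}\big).
\]
\end{theorem}

Since the bounds are uniform in $N\ge t$, they describe the stationary regime. In the next statement $\varrho_N$ is the conditional law, given the gates, of the state of the memory just before the closing step.

\begin{theorem}\label{thm:limit}
Assume that $\supp\chi$ contains the identity. Let $t\ge3$ be odd, $\Psi_0=e_0^{\otimes N}$ and $A=\{1,\dots,a\}$ with $a<t$. Then $\mu_t$ satisfies \pur\ and \irr. As $N\to\infty$ along even integers, $\varrho_N$ converges almost surely to a random probability measure $\varrho_\infty$ with $\ee\varrho_\infty=\nu\inv$, and $\nu_A$ converges almost surely to the image of $\varrho_\infty$ under the closing step. Under the assumptions of Theorems~\ref{thm:main} and~\ref{thm:large}, this image satisfies their bounds with $L=t$.
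\end{theorem}

The proof gives $\beta=1/2200$, and we have not tried to improve this value. For a fixed region the error is expected to be exponentially small in $t$ \cite{IH}. We do not reach that rate.

\medskip
Earlier results on deep thermalization, surveyed in \cite{Review}, are mainly of two kinds.
\begin{itemize}
\item Some assume that the whole state, or the measurement basis, is globally random. This is the case in \cite{GLMTZ}, and in \cite{Cotler}, where state designs are used. The sharpest statements \cite{GMQX,MHHP} obtain $r$ moments of $\nu_A$ from a global design of order $2r$. For local circuits they require a depth that diverges with $N$, even with the logarithmic-depth designs of \cite{SHH}.
\item Others take $N\to\infty$ at fixed depth in a solvable model. They cover dual-unitary circuits with adapted initial states and measurements \cite{HC,CL,IH} (see \cite{AH} for finite chains), and random circuits in the limit $q\to\infty$ \cite{CD}.
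\end{itemize}
For generic circuits at fixed $q$, the conjecture has been supported by numerics and physical arguments \cite{IH,HMHH}. We know of no earlier proof, even for Haar gates and the second moment.

There are two difficulties. The measure $\nu_A$ is not a polynomial in $\Psi$, and the weights in \eqref{eq:proj} fluctuate by factors that diverge with $N$. Conditioning on everything outside a light cone reduces the problem to at most $2L$ sites in an arbitrary initial state. On $k$ copies of this cone, the spectral gap of Brand\~ao, Harrow and Horodecki \cite{BHH} gains a factor $e^{-cL}$ in Hilbert--Schmidt norm, while passing through that norm costs a power of $q^{kL}$. The main step removes nearly all of this cost with a number of layers polynomial in $k$. It follows the method of Nash \cite{Nash} (see \cite{KT} for matrix algebras), together with a conjugation in the manner of Combes and Thomas \cite{CT}. Entropy has been used to study designs in \cite{GJLL,LaR}, and the comparison of $\nu_A$ with polynomial moments goes back to \cite{Cotler}. We obtain moments up to an order that is a power of $L$, which gives \eqref{eq:main1}. An estimate on oscillatory integrals then gives \eqref{eq:main2}.

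Section~\ref{sec:nash} contains the Nash inequality. Section~\ref{sec:moments} deals with moments and proves Theorem~\ref{thm:large}. Theorems~\ref{thm:main} and~\ref{thm:limit} are proved in Sections~\ref{sec:wass} and~\ref{sec:limit}.

\smallskip
\paragraph{\textbf{Notation}} We write $[q]=\{0,\dots,q-1\}$. For a set of sites $I$, the space $\hh_I=(\cc^q)^{\otimes I}$ has basis $(e_z)_{z\in[q]^I}$. If $\Phi\in\hh_I$ and $z\in[q]^{I'}$ with $I'\subset I$, then $\Phi_z=e_z^*\Phi\in\hh_{I\setminus I'}$. The ray of a vector $x$ is $\hat x$, and $\pi_{\hat x}$ is the projector onto it. The norms $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$ of an operator are the trace, Hilbert--Schmidt and operator norms. A standard Gaussian vector $G$ is circularly symmetric with covariance $\ee\,GG^*=\id$. The \emph{bond} $x$ is the pair of sites $\{x,x+1\}$. Assumption \gen\ is in force in Sections~\ref{sec:nash} to~\ref{sec:wass}.

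\section{Anticoncentration in a few layers}\label{sec:nash}

In this section we show that a number of layers polynomial in $k$ brings the averaged state of $k$ copies close to the maximally mixed state, on the scale of Rényi entropy per site.

\subsection{Copies of the chain}
Fix $k\in\nn$ and an interval $I$ of $n$ sites. The operators on $\hh_I^{\otimes k}$ form a Hilbert space for $\langle f,h\rangle=\tr f^*h$. A unitary $u$ on some of the sites acts on this space by $f\mapsto u^{\otimes k}f(u^*)^{\otimes k}$. For an interval $B\subset I$, let $E_B$ be the average of this action over the Haar measure of $U(\hh_B)$. It is an orthogonal projection, and $E_BE_{B'}=E_B$ if $B'\subset B$.

For a bond $x$, write $E_x=E_{\{x,x+1\}}$ and $Q_x=1-E_x$, and let $T_x$ be the average of the action over a gate of law $\chi$ on that bond. The map $T_x$ commutes with $E_B$ if the bond is contained in $B$ or disjoint from it, and $T_xE_x=E_x$. Both $T_x$ and $T_x^*$ are contractions, and both send density matrices to density matrices.

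We use two published results. By \cite[Theorem~5]{BHH}, there is $c(q)>0$ such that for all $k$ and all intervals $B$,
\[
\sum_{\text{bonds }x\text{ in }B}Q_x\ \ge\ c(q)\,k^{-10}\,(1-E_B).
\]
Next, let $\operatorname{gap}_r(\chi)=1-\max_\varpi\|\int\varpi\,\d\chi\|$, where $\varpi$ ranges over the nontrivial irreducible representations of $PU(q^2)$ with highest weight of length at most $r$. Varj\'u \cite[Theorem~6]{Var} proved that $\operatorname{gap}_r(\chi)\ge c\operatorname{gap}_{r_0}(\chi)(\log r)^{-A_0}$ for $r\ge r_0$, with constants $c,r_0,A_0$ that depend only on the group. If $\int\varpi\,\d\chi$ preserves the norm of a vector, that vector is fixed by all $\varpi(g^{-1}g')$ with $g,g'\in\supp\chi$. So \gen\ implies $\operatorname{gap}_{r_0}(\chi)>0$. The representations in the action on $k$ copies have highest weights of length $O(k)$.

We may therefore fix an integer $C_0\ge\max(1000,8\log q)$, depending only on $q$ and $\chi$, such that for all $k$, with
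\[
K=C_0k^{10},
\]
we have
\begin{equation}\label{eq:gaps}
\sum_{\text{bonds }x\text{ in }B}Q_x\ge K^{-1}(1-E_B),\qquad\|T_xQ_x\|=\|T_x^*Q_x\|\le1-K^{-1}.
\end{equation}

Fix also an interval $I_0\subset I$. For a density matrix $f$ on $\hh_I^{\otimes k}$, define its Rényi entropy deficit and its energy by
\[
R(f)=\log\big(q^{kn}\|f\|_2^2\big),\qquad\mathcal E(f)=\sum_{\text{bonds }x\text{ in }I_0}\frac{\|Q_xf\|_2^2}{\|f\|_2^2}.
\]
Then $0\le R(f)\le kn\log q\le Kn$, and $R$ does not increase under $T_x$ or $T_x^*$.

\subsection{A Nash inequality}
A state of low energy has a small deficit.

\begin{lemma}\label{lem:nash}
Let $b$ be an integer with $K\le b\le|I_0|$. For every density matrix $f$,
\[
R(f)\le K|I\setminus I_0|+\frac{Kn}{b}+K^2b\,\mathcal E(f).
\]
\end{lemma}

\begin{proof}
Put $\rho=f^2/\|f\|_2^2$. The Rényi entropy of order $1/2$ of $\rho$ equals $-\log\|f\|_2^2$, and it is at least the von Neumann entropy $S(\rho)$. Hence $R(f)\le kn\log q-S(\rho)$. For a set of sites $B$, let
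\[
\Delta_B(\rho)=k|B|\log q-S(B|B^c)_\rho,
\]
where $S(B|B^c)$ is the conditional entropy of the $k$ copies of $B$ given the $k$ copies of $I\setminus B$. Cut $I_0$ into intervals with lengths in $[b,2b)$, and add $I\setminus I_0$ as one more block. The chain rule and strong subadditivity \cite{LR} give
\begin{equation}\label{eq:ssa}
R(f)\le\sum_{\text{blocks }B}\Delta_B(\rho).
\end{equation}
We need three standard properties of conditional entropy. The function $\Delta_B$ takes values in $[0,2k|B|\log q]$, it is convex, and
\begin{equation}\label{eq:almost}
\Delta_B\big(\tfrac12(\rho+\rho')\big)\ge\tfrac12\Delta_B(\rho)+\tfrac12\Delta_B(\rho')-\log2.
\end{equation}
The first one bounds the contribution of $I\setminus I_0$ by $K|I\setminus I_0|$.

Let $B$ be one of the other blocks and $p=q^{|B|}$, so that $p\ge2k$. We claim that every density matrix $\sigma$ with $E_B\sigma=\sigma$ satisfies
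\begin{equation}\label{eq:SW}
\Delta_B(\sigma)\le k\log(2k).
\end{equation}
By Schur--Weyl duality, $\hh_B^{\otimes k}=\bigoplus_\lambda\mathcal V_\lambda\otimes\mathcal S_\lambda$, with $\mathcal V_\lambda$ irreducible for $U(p)$ and $\mathcal S_\lambda$ irreducible for the symmetric group. Invariance gives $\sigma=\bigoplus_\lambda(\dim\mathcal V_\lambda)^{-1}\id\otimes\sigma_\lambda$ with $\sigma_\lambda\ge0$ on $\mathcal S_\lambda\otimes\hh_{B^c}^{\otimes k}$. If $\sigma_{B^c}$ is the marginal of $\sigma$, then
\[
\sigma_\lambda\le\dim\mathcal S_\lambda\;\id\otimes\tr_{\mathcal S_\lambda}\sigma_\lambda\le\dim\mathcal S_\lambda\;\id\otimes\sigma_{B^c}.
\]
The hook-content formula gives $\dim\mathcal V_\lambda/\dim\mathcal S_\lambda\ge(p-k)^k/k!\ge(p/2k)^k$. Therefore $\sigma\le(2k)^k\,p^{-k}\id\otimes\sigma_{B^c}$. Since $\Delta_B(\sigma)$ is the relative entropy of $\sigma$ with respect to $p^{-k}\id\otimes\sigma_{B^c}$, this proves \eqref{eq:SW}.

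Now write $f=f_0+f_1$ with $f_0=E_Bf$, and put $\delta_B=\|f_1\|_2^2/\|f\|_2^2$. The operators $f_0$ and $f_1$ are self-adjoint and orthogonal. So $\rho'=(f_0-f_1)^2/\|f\|_2^2$ is a density matrix, and
\[
\tfrac12(\rho+\rho')=(f_0^2+f_1^2)/\|f\|_2^2.
\]
As $f_0^2$ is fixed by $E_B$, convexity and \eqref{eq:SW} bound $\Delta_B$ of this state by $k\log(2k)+2k|B|\delta_B\log q$. By \eqref{eq:almost},
\[
\Delta_B(\rho)\le2k\log(2k)+2\log2+4k|B|\delta_B\log q\le K+Kb\,\delta_B.
\]
There are at most $n/b$ such blocks, and $\sum_B\delta_B\le K\mathcal E(f)$ by \eqref{eq:gaps}. The lemma follows from \eqref{eq:ssa}.
\end{proof}

\subsection{Energy after a sweep}
A \emph{sweep} is a product, in any order, of maps $T_x$ or $T_x^*$, in which each bond of $I$ occurs at most once and each bond of $I_0$ occurs exactly once. A sweep that barely lowers the deficit leaves a state of low energy.

\begin{lemma}\label{lem:sweep}
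Let $P$ be a sweep and $0<\alpha\le K^{-1}$. For every density matrix $f$,
\[
\mathcal E(Pf)\le\alpha^{-1}\big(R(f)-R(Pf)\big)+100K\alpha n.
\]
\end{lemma}

\begin{proof}
Let $H$ be the sum of the $Q_y$ over the bonds $y$ of $I_0$ of one given parity. These bonds are disjoint, so the terms commute. We first show that
\begin{equation}\label{eq:tilt}
\|e^{\alpha H}P\|^2\le e^{100K\alpha^2n}.
\end{equation}
Apply the factors of $P$ one at a time. At each stage, let $\Theta$ be the product of the $e^{\alpha Q_y}$ over the terms of $H$ whose bond has already occurred. Initially $\Theta=1$, and finally $\Theta=e^{\alpha H}$. Let $T$ be the next factor, acting on the bond $x$, and let $\Theta'$ be the next weight. It suffices to show that $\|\Theta'T\Theta^{-1}\|^2\le1+100K\alpha^2$.

If $Q_x$ is a term of $H$, then $T$ commutes with $\Theta$, and
\[
\|\Theta'T\Theta^{-1}\|=\|e^{\alpha Q_x}T\|\le\max\big(1,e^\alpha(1-K^{-1})\big)=1.
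\]
Otherwise $\Theta'T\Theta^{-1}=\Theta_0T\Theta_0^{-1}$, where $\Theta_0$ consists of those factors of $\Theta$ that lie on the bonds $x\pm1$. We have $\Theta_0\ge1$ and $\|\Theta_0^2-1\|\le e^{4\alpha}-1\le5\alpha$. For any $w$, \eqref{eq:gaps} gives $\|Tw\|_2^2\le\|w\|_2^2-K^{-1}\|Q_xw\|_2^2$, and moreover $\|Tw-w\|_2\le2\|Q_xw\|_2$. Hence
\begin{align*}
\|\Theta_0Tw\|_2^2-\|\Theta_0w\|_2^2
&=\|Tw\|_2^2-\|w\|_2^2+\langle Tw,(\Theta_0^2-1)Tw\rangle-\langle w,(\Theta_0^2-1)w\rangle\\
&\le-K^{-1}\|Q_xw\|_2^2+20\alpha\|Q_xw\|_2\|w\|_2\\
&\le100K\alpha^2\|\Theta_0w\|_2^2.
\end{align*}
This proves \eqref{eq:tilt}. By Jensen's inequality for the spectral measure of $H$,
\[
\exp\Big(2\alpha\frac{\langle Pf,HPf\rangle}{\|Pf\|_2^2}\Big)\le\frac{\|e^{\alpha H}Pf\|_2^2}{\|Pf\|_2^2}\le\exp\big(100K\alpha^2n+R(f)-R(Pf)\big).
\]
Take logarithms and add the inequalities for the two parities.
\end{proof}

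\begin{proposition}\label{prop:anti}
Let $\tau=K^{29}$ and assume $|I_0|\ge K^6$. For any sweeps $P_1,\dots,P_\tau$ and any density matrix $f$,
\[
R(P_\tau\cdots P_1f)\le K|I\setminus I_0|+3nK^{-5}.
\]
\end{proposition}

\begin{proof}
The deficit is nonincreasing and lies in $[0,Kn]$, so one of the sweeps lowers it by at most $nK^{-28}$. Lemma~\ref{lem:sweep} with $\alpha=K^{-15}$ shows that the energy just after this sweep is at most $2nK^{-13}$. Lemma~\ref{lem:nash} with $b=K^6$ gives the stated bound at that time, and hence at all later times.
\end{proof}

\section{Moments of the conditional state}\label{sec:moments}

Throughout this section $k$ is even and
\begin{equation}\label{eq:param}
L\ge K^{36},\qquad m=\lfloor L/K^4\rfloor\ge K^{32}.
\end{equation}
We assume $|A|\le m$, and fix an interval $W$ of $m$ sites that contains $A$. Let $\Phi_W\in\hh_W$ be the unit vector obtained from $\Psi$ by measuring all sites outside $W$ and normalizing. From now on, $\pp$ and $\ee$ refer to the joint law of the gates and of these outcomes. We will show that, with high probability, the amplitudes of $\Phi_W$ have the same empirical moments as a Gaussian vector.

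\subsection{Reduction to a light cone}
Fix a site $o\in A$. Let $I$ be the set of sites of the chain at distance less than $L$ from $o$. Its cardinality $n$ satisfies $L\le n\le2L$. Let $\cone$ be the set of gates $g_{x,s}$ whose two sites are at distance less than $L-s$ from $o$.

A gate that shares a site with a gate of $\cone$ and comes after it belongs to $\cone$. The circuit can therefore be written $U_\cone U'$, where $U_\cone$ is made of the gates of $\cone$ and acts on $I$, and $U'$ is made of the other gates. The measurement of the sites outside $I$ commutes with $U_\cone$. So, conditionally on $U'$ and on the outcomes outside $I$, the gates of $\cone$ are still independent of law $\chi$, and they act on a fixed unit vector of $\hh_I$.

Let $P$ be the product of the maps $T_x$ over the gates of $\cone$, in the order of the circuit. We define sweeps with respect to
\[
I_0=\{y\in I:|y-o|<L-4\tau\},\qquad\tau=K^{29}.
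\]

\begin{lemma}\label{lem:split}
One can write $P=P_{\rm top}P_{\rm mid}P_{\rm bot}$, where $P_{\rm top}$ consists of the gates with $s<2\tau$, each of $P_{\rm top}^*$ and $P_{\rm bot}$ is a product of $\tau$ sweeps, and $P_{\rm mid}$ contains every gate with $2\tau\le s\le L/4$ whose sites are at distance less than $L/2$ from $o$.
\end{lemma}

\begin{proof}
For a bond of $I_0$, all gates with $s\le4\tau$ belong to $\cone$. So the layers $s<2\tau$, taken two at a time, form $\tau$ sweeps.

On each bond, number the gates of $\cone$ with $s\ge2\tau$ as $1,2,\dots$ in the order of application, and call this number the rank. Between two consecutive ranked gates of a bond there is a ranked gate on each adjacent bond. Consequently, if a gate of rank $j$ is applied before a gate on an adjacent bond, the latter has rank at least $j$. We may thus apply first all gates of rank $1$, then all gates of rank $2$, and so on. For $j\le\tau$ the gates of rank $j$ form a sweep. Let $P_{\rm bot}$ be the product of these $\tau$ sweeps, and let $P_{\rm mid}$ contain the remaining ranked gates, layer by layer.

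A bond whose sites are at distance less than $L/2$ from $o$ carries more than $\tau$ gates of $\cone$ with $L/4<s\le L/2$. Its gates with $s\le L/4$ are therefore not in $P_{\rm bot}$.
\end{proof}

\subsection{Unnormalized moments}
The middle part of the cone is handled by the spectral gap.

\begin{lemma}\label{lem:two}
Let $B$ be an interval. Let $T$ be the product of the $T_x^*$ over the bonds of $B$ of one parity, and $T'$ the product over those of the other parity. If $E_Bf=0$, then
\[
\|T'Tf\|_2^2\le\big(1-\tfrac1{15K^2}\big)\|f\|_2^2.
\]
\end{lemma}

\begin{proof}
Let $E$ and $E'$ be the corresponding products of the $E_x$, and take $\|f\|_2=1$. The detectability lemma \cite{AAV} states that, for a frustration-free sum of projections $Q_x$ with gap $\gamma$ in which each term fails to commute with at most two others, the product of the $1-Q_x$ has squared norm at most $(1+\gamma/4)^{-1}$ on the orthogonal complement of the ground space. By \eqref{eq:gaps}, $1-\|E'Ef\|_2^2\ge1/(5K)$.

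Put $u=\|(1-E)f\|_2$ and $u'=\|(1-E')Tf\|_2$. Since $\|Tf-Ef\|_2\le u$,
\[
\frac1{5K}\le u^2+\|(1-E')Ef\|_2^2\le u^2+(u+u')^2\le3(u^2+u'^2).
\]
By \eqref{eq:gaps}, $T(1-E)$ and $T'(1-E')$ have norm at most $1-K^{-1}$. Hence $1-\|T'Tf\|_2^2\ge K^{-1}(u^2+u'^2)$, which proves the lemma.
\end{proof}

\begin{proposition}\label{prop:unnorm}
Let $\Phi\in\hh_I$ be a fixed unit vector and $z\in[q]^{I\setminus W}$. Put $X_z=(U_\cone\Phi)_z\in\hh_W$ and $\omega=q^{k(n-m)}\,\ee\,(X_zX_z^*)^{\otimes k}$. Then
\[
\tr\omega\le e^{7L/K^5},\qquad\|\omega-E_W\omega\|_1\le e^{-L/K^3}.
\]
\end{proposition}

\begin{proof}
For an operator $\sigma$ on $\hh_W^{\otimes k}$, write $\tilde\sigma=\sigma\otimes(e_ze_z^*)^{\otimes k}$. By independence of the gates,
\begin{equation}\label{eq:pairing}
\langle\sigma,\omega\rangle=q^{k(n-m)}\big\langle P_{\rm mid}^*P_{\rm top}^*\tilde\sigma,\ P_{\rm bot}(\Phi\Phi^*)^{\otimes k}\big\rangle.
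\end{equation}
Put $R_0=7L/K^5$. Since $|I\setminus I_0|\le8\tau$ and $n\le2L$, the bound in Proposition~\ref{prop:anti} is at most $R_0$. Thus $P_{\rm top}^*$ and $P_{\rm bot}$ send every density matrix to an operator of Hilbert--Schmidt norm at most $q^{-kn/2}e^{R_0/2}$. Applying \eqref{eq:pairing} to all density matrices $\sigma$ gives $\|\omega\|\le q^{-km}e^{R_0}$, and the first bound follows.

Let $\sigma$ be a density matrix and $f_0=\tilde\sigma-E_W\tilde\sigma$. Let $f_s$ be the image of $f_0$ under the first $s$ layers of $P_{\rm mid}^*P_{\rm top}^*$, which are the layers $0,\dots,s-1$. Since $E_W\sigma$ is also a density matrix, $\|f_{2\tau}\|_2\le2q^{-kn/2}e^{R_0/2}$.

Define intervals $B_s$ as follows. Set $B_0=W$, and obtain $B_{s+1}$ from $B_s$ by adding at most one site on each side, so that no gate of $\cone$ in layer $s$ has exactly one site in $B_{s+1}$. Then $E_{B_{s+1}}$ commutes with each map of that layer. By induction, $E_{B_s}f_s=0$ for all $s$.

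Suppose that $2\tau\le s\le L/4-1$. The interval $B_{s+1}$ lies at distance less than $L/2$ from $o$, so the layers $s$ and $s+1$ of $P_{\rm mid}$ contain all of its bonds. Apply first the maps of layer $s$ outside $B_{s+1}$. They are contractions and preserve the kernel of $E_{B_{s+1}}$. Apply next the maps of the two layers inside $B_{s+1}$, and last the other maps of layer $s+1$. Lemma~\ref{lem:two} gives
\[
\|f_{s+2}\|_2^2\le\big(1-\tfrac1{15K^2}\big)\|f_s\|_2^2.
\]
We can use this for at least $L/10$ disjoint pairs of layers. Returning to \eqref{eq:pairing}, we obtain
\[
|\langle\sigma,\omega-E_W\omega\rangle|=|\langle\sigma-E_W\sigma,\omega\rangle|\le2q^{-km}\exp\Big(R_0-\frac L{300K^2}\Big)\le q^{-km}e^{-L/K^3}.
\]
This bounds the operator norm of $\omega-E_W\omega$, and the dimension is $q^{km}$.
\end{proof}

\subsection{Normalized moments}
We now restore the normalization. The point is to apply Proposition~\ref{prop:unnorm} only to nonnegative polynomials, for which Jensen's inequality can be used.

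Let $V$ be a set of sites with $A\subset V\subset W$ and $|V|\le m/K$. To a vector $\Phi\in\hh_W$ we associate the random vector
\[
Y=e^{i\vartheta}q^{m/2}\,\Phi_z\in\hh_V,
\]
where $z\in[q]^{W\setminus V}$ and $\vartheta\in[0,2\pi)$ are uniform and independent. We write $\av$ for the average over $z$ and $\vartheta$ at fixed $\Phi$. With $G$ a standard Gaussian vector in $\hh_V$, put
\[
M_j(\Phi)=\av\,(YY^*)^{\otimes j},\qquad\Gamma_j=\ee\,(GG^*)^{\otimes j},\qquad\varepsilon=e^{-m/16}.
\]
We call a unit vector $\Phi$ \emph{good} if $\|M_j(\Phi)-\Gamma_j\|_2\le\varepsilon$ for all $j\le k/2$.

\begin{proposition}\label{prop:good}
The probability that $\Phi_W$ is not good is at most $ke^{-m/(8k)}$.
\end{proposition}

\begin{proof}
Fix $j\le k/2$ and consider the nonnegative polynomial
\[
p(\Phi)=\big\|M_j(\Phi)-\|\Phi\|^{2j}\Gamma_j\big\|_2^2\;\|\Phi\|^{2(k-2j)}.
\]
We have $M_j(\Phi)-\|\Phi\|^{2j}\Gamma_j=\mathcal L\big((\Phi\Phi^*)^{\otimes j}\big)$, where $\mathcal L$ is the difference of two completely positive maps, each of which multiplies traces of positive operators by at most $q^{mj}$. Hence $p(\Phi)=\tr\big(O(\Phi\Phi^*)^{\otimes k}\big)$, where $O$ is the image of the flip operator under $\mathcal L^*\otimes\mathcal L^*$, tensored with the identity. In particular $\|O\|\le4q^{km}$.

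Let $\bar p$ be the mean of $p$ on the unit sphere of $\hh_W$. A standard Gaussian vector $\Xi\in\hh_W$ is the product of its norm and an independent uniform unit vector, and
\[
\ee\|\Xi\|^{2j}=q^{mj}/c_j,\qquad c_j=\prod_{i<j}(1+iq^{-m})^{-1}\in[1-j^2q^{-m},1].
\]
Moreover $q^{-mj}M_j(\Xi)$ is the average of $q^{m-|V|}$ independent copies of $(GG^*)^{\otimes j}$. So on the unit sphere the mean of $M_j$ is $c_j\Gamma_j$, and the mean of $\|M_j\|_2^2$ is at most $\|\Gamma_j\|_2^2+q^{|V|-m}\ee\|G\|^{4j}$. Since $\|\Gamma_j\|_2^2\le\ee\|G\|^{4j}\le(q^{|V|}+k)^k$, we get
\[
\bar p\le k^2q^{|V|-m}(q^{|V|}+k)^k\le q^{-m/2},
\]
where we used $|V|\le m/K$ and \eqref{eq:param}.

Condition on the gates outside $\cone$ and the outcomes outside $I$, and let $X_z$ and $\omega$ be as in Proposition~\ref{prop:unnorm}. The operator $\omega$ is supported on the symmetric subspace, which is irreducible for $U(\hh_W)$. Therefore $\tr(OE_W\omega)=\bar p\,\tr\omega$, and
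\[
q^{k(n-m)}\,\ee\,p(X_z)=\tr(O\omega)\le e^{7L/K^5}q^{-m/2}+4q^{km}e^{-L/K^3}\le e^{-m/4}.
\]
Given the gates, the outcome $z$ has probability $\|X_z\|^2$. As $p$ is homogeneous of degree $2k$, Jensen's inequality gives
\[
\ee\,p(\Phi_W)^{1/k}=\sum_{z\in[q]^{I\setminus W}}\ee\,p(X_z)^{1/k}\le\sum_{z}\big(\ee\,p(X_z)\big)^{1/k}\le e^{-m/(4k)}.
\]
The bound does not depend on the conditioning. By Markov's inequality, $\pp\big(p(\Phi_W)>e^{-m/8}\big)\le e^{-m/(8k)}$. It remains to sum over $j$.
\end{proof}

For a unit vector $\Phi\in\hh_W$, let $\nu_\Phi$ be the law of the state left in $A$ after measuring $W\setminus A$. Put $d=q^{|A|}$. Then
\begin{equation}\label{eq:nuPhi}
\int f\,\d\nu_\Phi=q^{-|V\setminus A|}\sum_{y\in[q]^{V\setminus A}}\av\,h_f(Y_y),\qquad h_f(\psi)=\frac{\|\psi\|^2}{d}f(\hat\psi).
\end{equation}
If $Y$ is replaced by $G$, the right-hand side becomes $\int f\,\d\nu\unif$. Also, $\nu_A$ is the conditional expectation of $\nu_{\Phi_W}$ given the gates. By convexity, it suffices to prove Theorems~\ref{thm:main} and~\ref{thm:large} with $\nu_{\Phi_W}$ in place of $\nu_A$.

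\begin{proof}[Proof of Theorem~\ref{thm:large}]
Take $k=4r$ and $V=A$. By enlarging $C$ we may assume \eqref{eq:param}, and we choose $c$ so small that $|A|\le m/K$. Let $\Phi$ be good and put $w=\|Y\|^2/d$. By \eqref{eq:nuPhi},
\[
\Big\|\int\pi_{\hat x}^{\otimes r}\,\d\nu_\Phi-d^{-r}M_r(\Phi)\Big\|_1\le\big(\av(w-w^r)^2\big)^{1/2}.
\]
For $j\le2r$ we have $d^{-j}\|M_j(\Phi)-\Gamma_j\|_1\le\varepsilon$, and $d^{-j}\Gamma_j$ is the $j$-th moment of $\nu\unif$ multiplied by a scalar $1+O_r(1/d)$. Taking traces gives $\av\,w^j=1+O_r(1/d+\varepsilon)$, hence $\av(w-w^r)^2=O_r(1/d+\varepsilon)$. The $r$-th moments of $\nu_\Phi$ and $\nu\unif$ are therefore at distance $O_r(d^{-1/2}+\varepsilon^{1/2})$. We conclude by Proposition~\ref{prop:good}.
\end{proof}

\section{Convergence in Wasserstein metric}\label{sec:wass}

In this section $|A|=a$ is fixed, constants may depend on $q$, $\chi$ and $a$, and we may assume that $L$ is large. Let $k$ be the largest even integer for which $K^{36}\le L$. Then $k\ge cL^{1/360}$, and $\Phi_W$ is good with probability at least $1-e^{-k}$.

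For $y\in[q]^{V\setminus A}$ and $\xi\in\hh_A$, consider the characteristic function
\[
F_y(\xi)=\av\,e^{i\Re\langle\xi,Y_y\rangle},
\]
which is a function of $\Phi$. Its Gaussian counterpart is $e^{-\|\xi\|^2/4}$. Let $\Phi$ be good. For $l\le k$ and unit vectors $w_1,\dots,w_l\in\hh_V$,
\begin{equation}\label{eq:mom}
\Big|\av\prod_{i=1}^l\Re\langle w_i,Y\rangle-\ee\prod_{i=1}^l\Re\langle w_i,G\rangle\Big|\le\varepsilon.
\end{equation}
Indeed, after expanding the real parts, each of the $2^l$ terms either vanishes by phase invariance or is $2^{-l}$ times a matrix element of $M_{l/2}(\Phi)-\Gamma_{l/2}$ between unit vectors. In particular $\av\|Y_y\|^4\le C$. Hence \eqref{eq:nuPhi} and the smoothing inequality of Appendix~\ref{app:smooth} give, for every $\Lambda\ge1$ and every good $\Phi$,
\begin{equation}\label{eq:smooth}
W_1(\nu_\Phi,\nu\unif)\le C\Lambda^{-1/2}+C\Lambda^{d+1}q^{-|V\setminus A|}\sum_y\int_{\|\xi\|\le\Lambda}\big|F_y(\xi)-e^{-\|\xi\|^2/4}\big|\,\d\xi.
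\end{equation}

\subsection{Low frequencies}

\begin{lemma}\label{lem:low}
If $\Phi$ is good and $\|\xi\|\le\sqrt k/2$, then $|F_y(\xi)-e^{-\|\xi\|^2/4}|\le3e^{-k/2}$.
\end{lemma}

\begin{proof}
Expand both characteristic functions to order $k-1$, and bound each remainder by the moment of order $k$. The Gaussian remainder is at most
\[
\frac{(\|\xi\|^2/4)^{k/2}}{(k/2)!}\le(e/8)^{k/2}\le e^{-k/2}.
\]
By \eqref{eq:mom}, the total error is at most $2e^{-k/2}+\varepsilon e^{\|\xi\|}$.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main1}]
Take $V=A$ and $\Lambda=\sqrt k/2$ in \eqref{eq:smooth}. Lemma~\ref{lem:low} gives $W_1(\nu_\Phi,\nu\unif)\le Ck^{-1/4}$ for good $\Phi$. Since $W_1\le1$ in all cases, the expectation is at most $CL^{-1/1440}$.
\end{proof}

\subsection{High frequencies}
We now assume \loc. By invariance of the last gate acting on each site, the law of $\Phi_W$ is invariant under products of one-site unitaries. We use this to turn $\ee|F_y(\xi)|^2$ into an oscillatory integral in many variables. The following deterministic estimate will bound that integral.

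\begin{lemma}\label{lem:osc}
Let $\varphi:\rr^J\to\rr$ be, in each variable $\theta_j$, a linear combination of $\cos\theta_j$ and $\sin\theta_j$. Assume that $\sup|\varphi|\le10J$ and $\max_j|\partial_j\varphi(0)|\ge1/2$. Let $\lambda\ge2000J^3$, put $\kappa=\sqrt{32J}$, and let $\zeta$ be a real Gaussian vector in $\rr^J$ with mean zero and identity covariance. Then
\[
\big|\ee\,e^{i\lambda\varphi(\kappa\zeta/\lambda)}\big|\le e^{-J}.
\]
\end{lemma}

\begin{proof}
Differentiation in $\theta_j$ acts on $\varphi$ as a translation by $\pi/2$. Also
\[
\varphi(\theta+iu\,\mathbf e_j)=\cosh(u)\,\varphi(\theta)+i\sinh(u)\,\partial_j\varphi(\theta),
\]
where $\mathbf e_j$ is the $j$-th coordinate vector. So all partial derivatives of the entire extension of $\varphi$ are bounded by $10eJ$ on the set $\{\sum_j|\Im\theta_j|\le1\}$. Write
\[
\lambda\varphi(\kappa\zeta/\lambda)=\lambda\varphi(0)+\kappa\,\nabla\varphi(0)\cdot\zeta+h(\zeta).
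\]
For complex $\zeta$ with $\sum_j|\Im\zeta_j|\le\lambda/\kappa$, Taylor's formula gives
\[
|h(\zeta)|\le\frac{\kappa^2}{2\lambda}\,10eJ\cdot J\|\zeta\|^2\le\frac{\|\zeta\|^2}4.
\]
Choose $j$ with $|\partial_j\varphi(0)|\ge1/2$. In the Gaussian integral, shift $\zeta_j$ by $\pm i\kappa/2$, with the sign of $\partial_j\varphi(0)$. The shift is allowed because the integrand is entire and has Gaussian decay in the strip. It multiplies the modulus of the density by $e^{\kappa^2/8}$, and the linear term contributes a factor at most $e^{-\kappa^2/4}$. The integral is therefore at most
\[
e^{\kappa^2/8-\kappa^2/4}\;\ee\,e^{(\|\zeta\|^2+\kappa^2/4)/4}=e^{-\kappa^2/16}\,2^{J/2}\le e^{-J}.\qedhere
\]
\end{proof}

Put $J=\lfloor k^{1/6}/16\rfloor$, so that $\sqrt k/2\ge2000J^3$. Let $V$ consist of $A$ and $J$ further sites of $W$, which we label $1,\dots,J$.

\begin{lemma}\label{lem:high}
Take $\Phi=\Phi_W$. For all $y$ and all $\|\xi\|\ge\sqrt k/2$, we have $\ee|F_y(\xi)|^2\le4e^{-J/5}$.
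\end{lemma}

\begin{proof}
Given $\Phi$, let $Y'$ be an independent copy of $Y$, and let $\av$ average over both. Put $\lambda=\|\xi\|$ and
\[
\varphi(\theta)=\Re\Big\langle\frac\xi\lambda\otimes\bigotimes_{j=1}^J\big(\cos\theta_j\,e_{y_j}+\sin\theta_j\,e_{y_j+1}\big),\ Y-Y'\Big\rangle,
\]
with $y_j+1$ taken modulo $q$. Then $|F_y(\xi)|^2=\av\,e^{i\lambda\varphi(0)}$. By the invariance of the law of $\Phi_W$, the quantity $\ee\,\av\,e^{i\lambda\varphi(\theta)}$ does not depend on $\theta$. We may thus average it over $\theta=\kappa\zeta/\lambda$. By Lemma~\ref{lem:osc}, $\ee|F_y(\xi)|^2$ is at most $e^{-J}$ plus the probability that $\varphi$ violates one of the two assumptions of that lemma. We estimate this probability given a good $\Phi$.

Expanding and using \eqref{eq:mom}, we see that the analogue of \eqref{eq:mom} holds for $Y-Y'$ and $G-G'$, where $G'$ is an independent copy of $G$, with error $3(2k)^k\varepsilon\le\varepsilon^{1/2}$. For orthonormal vectors $w_i$, the variables $\Re\langle w_i,G-G'\rangle$ are independent real Gaussians of variance one.

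Take a grid of at most $(7J)^J$ points in the torus such that every point is within $1/(2J)$ of a grid point in each coordinate. Since $\sup|\partial_j\varphi|=\sup|\varphi|$, the supremum of $|\varphi|$ is at most twice its maximum on the grid. At a fixed point, the moment of order $2J^2\le k$ of $\varphi(\theta)$ is at most $2(2J^2)^{J^2}$. By Markov's inequality, the event $\sup|\varphi|>10J$ has probability at most
\[
(7J)^J\cdot2\,(2/25)^{J^2}\le e^{-J}
\]
for large $J$.

Next, $\partial_j\varphi(0)=\Re\langle w_j,Y-Y'\rangle$ with orthonormal vectors $w_1,\dots,w_J$. The nonnegative polynomial $\prod_j\big(1-\partial_j\varphi(0)^2/4\big)^2$ has degree $4J\le k$, and its Gaussian mean is $(11/16)^J$. It is at least $(15/16)^{2J}$ when $\max_j|\partial_j\varphi(0)|<1/2$. This event therefore has probability at most
\[
(16/15)^{2J}\big((11/16)^J+(5/4)^{2J}\varepsilon^{1/2}\big)\le e^{-J/5}.
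\]
Adding the probability $e^{-k}$ that $\Phi_W$ is not good proves the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{eq:main2}]
By Lemmas~\ref{lem:low} and~\ref{lem:high}, for all $y$ and all $\xi$,
\[
\ee\,\big|F_y(\xi)-e^{-\|\xi\|^2/4}\big|\le Ce^{-J/10}.
\]
Taking expectations in \eqref{eq:smooth} gives
\[
\ee\,W_1(\nu_{\Phi_W},\nu\unif)\le e^{-k}+C\Lambda^{-1/2}+C\Lambda^{3d+1}e^{-J/10}.
\]
Choose $\Lambda=\exp\big(J/(30d+20)\big)$. Since $J\ge cL^{1/2160}$, the right-hand side is at most $C\exp(-L^{1/2200})$. This completes the proof of Theorem~\ref{thm:main}, with $\beta=1/2200$.
\end{proof}

\section{Thermodynamic limit}\label{sec:limit}

Besides the main theorem of \cite{BFPP}, we use the estimate \cite[Proposition~3.5]{BFPP}. It states that under \pur\ there are $C>0$, $\lambda<1$ and measurable maps $\hat y_n$ such that, for every initial law and all $l$ and $n$, the mean distance between $\hat x_{l+n}$ and $\hat y_n(v_{l+1},\dots,v_{l+n})$ is at most $C\lambda^n$. Here $v_1,v_2,\dots$ are the successive matrices drawn by the trajectory.

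\begin{proof}[Proof of Theorem~\ref{thm:limit}]
We first make the construction of the introduction precise. Let $N>t$ be even, and group the gates into diagonals according to the odd number $j=x+s$. If two gates share a site, the later one does not have a larger $j$. So the diagonals can be applied in decreasing order of $j$.

The gates with $j>N-1$ act on the last $t-1$ sites. They prepare a state $\hat x_0$ whose law $\nu_0$ does not depend on $N$. For $t\le j\le N-1$, the diagonal $j$ consists of $t$ gates acting from left to right on the sites $j-t+1,\dots,j+1$. The first two of these sites have not been touched before. The last two are not touched again, and can be measured at once. This is the step \eqref{eq:kraus}, with gates independent of the earlier steps. Finally, the gates with $j<t$ act on the first $t-1$ sites and belong to the closing step. Thus the memory follows the trajectory defined by $\mu_t$ for $(N-t+1)/2$ steps, and $\ee\varrho_N=\nu_0\Pi^{(N-t+1)/2}$.

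Taking all gates equal to the identity shows that, for every $y\in[q]^{t-1}$, the rank-one matrix $e_0^{\otimes(t-1)}e_y^*$ is a product of $(t-1)/2$ elements of $\supp\mu_t$. Every nonzero invariant subspace therefore contains $e_0^{\otimes(t-1)}$, which gives \irr. If a projector $\pi$ violated \pur, then by continuity $\pi e_ye_y^*\pi$ would be proportional to $\pi$ for all $y$. For $y$ with $\pi e_y\ne0$ this is impossible, since $\pi$ has rank at least two.

The last $n$ steps measure the sites $t,\dots,t+2n-1$. Given the gates, the law of these outcomes involves only the gates in their backward light cone, so it is the same for all $N\ge2n+2t$. The last $n$ matrices are functions of the gates and of these outcomes. Hence the conditional law of $\hat y_n$, evaluated at these matrices, is also the same for all such $N$. Comparing both $\varrho_N$ and $\varrho_{N+2}$ with this law gives
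\[
\ee\,W_1(\varrho_N,\varrho_{N+2})\le2C\lambda^{N/2-t}
\]
for large $N$. These bounds are summable, so $\varrho_N$ converges almost surely to some $\varrho_\infty$. Then $\nu_0\Pi^n$ converges to $\ee\varrho_\infty$, and this limit equals $\nu\inv$ by \cite[Theorem~1.1]{BFPP}.

For continuous $f$, the function $x\mapsto\sum_z\|x_z\|^2f(\hat x_z)$ is continuous on the unit sphere. So the closing step is continuous for the weak convergence of measures, and $\nu_A$ converges to the image of $\varrho_\infty$. The bounds of Theorems~\ref{thm:main} and~\ref{thm:large} pass to the limit by dominated convergence.
\end{proof}

\appendix
\section{A smoothing inequality}\label{app:smooth}

The following standard estimate was used in \eqref{eq:smooth}. The function $h_f$ is defined in \eqref{eq:nuPhi}.

\begin{lemma}
Let $\psi$ be a random vector in $\cc^d$ with $\ee\|\psi\|^4\le C_1$, and let $G$ be a standard Gaussian vector in $\cc^d$. There is $C=C(d,C_1)$ such that for every $1$-Lipschitz function $f$ on $\P(\cc^d)$ with $|f|\le1$, and every $\Lambda\ge1$,
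\[
|\ee\,h_f(\psi)-\ee\,h_f(G)|\le C\Lambda^{-1/2}+C\Lambda^{d+1}\int_{\|\xi\|\le\Lambda}\big|\ee\,e^{i\Re\langle\xi,\psi\rangle}-e^{-\|\xi\|^2/4}\big|\,\d\xi.
\]
\end{lemma}

\begin{proof}
Let $h$ be the product of $h_f$ and the radial piecewise linear cutoff equal to $1$ for $\|\psi\|\le\Lambda^{1/2}$ and to $0$ for $\|\psi\|\ge2\Lambda^{1/2}$. By the fourth moment bound, replacing $h_f$ by $h$ changes both expectations by at most $C/\Lambda$. The function $h$ has Lipschitz constant at most $C\Lambda^{1/2}$ and $L^1$ norm at most $C\Lambda^{d+1}$.

Fix a Schwartz function of integral one whose Fourier transform is supported in the unit ball, and convolve $h$ with its rescaling to the scale $1/\Lambda$. This changes $h$ uniformly by at most $C\Lambda^{-1/2}$. The convolution has a Fourier transform supported in $\{\|\xi\|\le\Lambda\}$ and bounded by $C\Lambda^{d+1}$. The lemma follows by Fourier inversion.
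\end{proof}

Since the projective space has diameter one, the restriction $|f|\le1$ does not change the supremum that defines $W_1$.

\end{document}
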